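\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\stmod}{{\sf stmod}}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\kos}{/\!\!/}
\newcommand{\kk}{\Bbbk}
\newcommand{\bK}{\mathbf K}
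\newcommand{\bI}{\mathbf I}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\mc}{\mathcal}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Complete primeness and the growth of tensor powers]{Completely prime ideals and the growth of tensor powers in stable module categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Benson and Symonds introduced the rate $\gamma(M)$ at which the non-projective part of the tensor powers of a modular representation $M$ grows. They raised the questions of whether $\gamma(M)$ is an algebraic integer and whether $\gamma(M\otimes M^*)=\gamma(M)^2$.

We answer both questions affirmatively for all finite group schemes, by means of a numerical form of the tensor product property for supports. Each closed point of the support variety carries a multiplicative growth rate, which is a Frobenius--Perron dimension in a higher Verlinde category. We prove that $\gamma(M)$ is the largest of these local rates. In particular, $\gamma(M)$ is a real cyclotomic integer.

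We also compute $\gamma$ for the noncocommutative Hopf algebras of Benson and Witherspoon. For these algebras the identity $\gamma(M\otimes M^*)=\gamma(M)^2$ holds for all $M$ exactly when every prime ideal of the stable category is completely prime.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Complete Primeness}
A thick ideal of a monoidal triangulated category is {\em completely prime} if it is proper and contains $A$ or $B$ whenever it contains $A\otimes B$. Nakano, Vashaw and Yakimov \cite{NVY} showed that the universal support has the tensor product property if and only if all prime ideals are completely prime. They gave two tests for this condition:
\begin{itemize}
\item it holds if every thick right ideal is two-sided \cite[Theorem 3.2.1]{NVY};
\item it fails if all objects are dualizable and some nonzero object is tensor nilpotent \cite[Theorem 4.2.1]{NVY}.
\end{itemize}
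The second test comes from the fact that a dualizable object $Z$ is a summand of $Z\otimes Z^*\otimes Z$.

A support only records whether an object vanishes at a prime. In this paper we measure how large the object is there. The two tests are applied in Section \ref{BW}.

\subsection{Growth of Tensor Powers}
Let $M$ be a finite dimensional representation of a finite group, or of a finite group scheme, in characteristic $p>0$. Write $c(M)$ for the dimension of the module left after all projective summands of $M$ are removed. Benson and Symonds \cite{BS} studied the invariant
\[
\gamma(M)=\lim_{n\to\infty}c(M^{\otimes n})^{1/n}.
\]
For finite groups they proved that $\gamma$ is detected on elementary abelian subgroups, and that it takes no value strictly between $1$ and $\sqrt2$. They also showed that the numbers $2\cos(\pi/q)$, for $q$ a power of $p$, occur as values. Benson \cite{Be} developed the theory further through commutative Banach algebras. The following questions go back to these two works.
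\medskip

\noindent{\bf Problem.} Is $\gamma(M)$ always an algebraic integer? Does the identity $\gamma(M\otimes M^*)=\gamma(M)^2$ always hold? If $1<\gamma(M)<2$, must $\gamma(M)$ have the form $2\cos(\pi/m)$?
\medskip

There are results for modules whose tensor powers have finitely many indecomposable summands up to syzygies \cite{BS,CHU}. Coulembier, Etingof and Ostrik \cite{CEO} determined the possible growth rates of a different sequence, the number of summands of $M^{\otimes n}$ of dimension prime to $p$. That sequence is controlled by the semisimplification of the category. The semisimplification discards every indecomposable module of dimension divisible by $p$, so it does not determine $\gamma$.

\subsection{Main Results}
For a fixed $M$, the modules $Z$ for which $c(Z\otimes M^{\otimes n})$ grows more slowly than a given rate form a one-sided thick ideal. For a finite group scheme $G$ these ideals are two-sided and are determined by supports. This gives a local growth rate $\gamma_x(M)$ at each closed point $x$ of the projective support variety of $G$. We prove the following.
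\begin{enumerate}
\item[(i)] The invariant $\gamma(M)$ is the maximum of the local rates $\gamma_x(M)$ (Theorem \ref{local-global}).
\item[(ii)] Each $\gamma_x(M)$ is the Frobenius--Perron dimension of an object in a higher Verlinde category. The local rates satisfy the {\em numerical tensor product property}
\[
\gamma_x(M\otimes N)=\gamma_x(M)\gamma_x(N),
\]
and the zeros of $\gamma_x$ form the completely prime ideal belonging to $x$ (Theorem \ref{local-rate}).
\item[(iii)] All three questions in the Problem have positive answers, for every finite group scheme. For a finite group of $p$-rank $r$ one has $\gamma(M)\in\ZZ[2\cos(\pi/p^r)]$ (Theorem \ref{main} and Corollary \ref{answers}).
\item[(iv)] For the Hopf algebras of Benson and Witherspoon \cite{BW}, $\gamma(M)$ is the spectral radius of a matrix of local rates. The identity $\gamma(M\otimes M^*)=\gamma(M)^2$ holds for all $M$ if and only if all prime ideals are completely prime (Theorems \ref{matrix} and \ref{equiv}).
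\end{enumerate}

The functors used in (ii) go from representations of a finite subgroup of $\Ga$ to a Verlinde category. Functors of this kind were proposed by Coulembier and Flake \cite{CF1}, who conjectured that they are monoidal. Their conjecture, and the related Benson--Etingof--Ostrik conjecture for finite tensor categories, are the subject of the recent preprints \cite{O,CF2,Sh}. We claim no priority for the existence of these functors. We give a direct proof in Proposition \ref{functor} because we need to compare their values with stable morphism spaces. Nothing below depends on those preprints. To our knowledge, the passage from local to global growth in (i) and the results (iii) and (iv) are new.

\section{Preliminaries on stable categories and supports}

\subsection{Growth Rates}
Throughout, $\kk$ is an algebraically closed field of characteristic $p>0$ and modules are finite dimensional. The assumption on $\kk$ loses nothing. A module has a nonzero projective summand exactly when its trace ideal is not nilpotent, so $c$ is unchanged by extension of the field.

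Let $H$ be a finite dimensional Hopf algebra, and let $\bK=\stmod(H)$, with suspension $\Sigma$. Then $c(X)$ is the least dimension of a module stably isomorphic to $X$. We have
\begin{equation}\label{c-props}
c(X\oplus Y)=c(X)+c(Y),\quad c(X\otimes Y)\le c(X)c(Y),\quad c(Y)\le c(X)+c(Z),
\end{equation}
the last for every distinguished triangle $X\to Y\to Z\to\Sigma X$. Indeed, $Y$ is represented by an extension of any representative of $Z$ by any representative of $X$. The limit defining $\gamma(M)$ exists by submultiplicativity.

Let $S$ be the direct sum of the simple modules, and put $h(X)=\dim\sHom(S,X)$. If $X$ has no projective summand, then $h(X)$ is the length of its socle. Hence
\begin{equation}\label{h-c}
h(X)\le c(X)\le (\dim H)\,h(X).
\end{equation}
For $Z,M\in\bK$ set
\[
\gamma(Z;M)=\limsup_{n\to\infty}c(Z\otimes M^{\otimes n})^{1/n}.
\]
Then $\gamma(Z;M)\le\gamma(M)\le c(M)$. Since $\Sigma^{\pm1}Z\cong\Sigma^{\pm1}\kk\otimes Z$, the relations \eqref{c-props} give the following.

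\begin{lemma}\label{ideals}
For $t\ge0$, the objects $Z$ with $\gamma(Z;M)\le t$ form a thick left ideal of $\bK$. For $t>0$, so do the objects with $\gamma(Z;M)<t$.
\end{lemma}

\subsection{Supports for Finite Group Schemes}\label{supports}
From here until Section \ref{BW}, $H=\kk G$ is the group algebra of a finite group scheme, and we assume that it is not semisimple. The category $\bK$ is symmetric, so left ideals are two-sided. Let $R$ be the even part of $\operatorname{H}^\bullet(G,\kk)$. The support $W(X)\subseteq\Proj R$ is the support of the $R$-module $\Ext^\bullet(S,X)$.

Call a subgroup scheme $\mc E\subseteq G$ {\em elementary} if it is isomorphic to $\mathbb G_{a(s)}\times(\ZZ/p)^t$ for some $s,t\geq 0$. In that case $\kk\mc E\cong\kk[u_1,\dots,u_{s+t}]/(u_i^p)$. Let $J$ be its radical. Each $u\in J\setminus J^2$ defines a closed point $[u]\in\Proj R$, by restriction of cohomology to the subalgebra $\kk[u]\cong\kk[X]/(X^p)$. We will use the following known results.

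\begin{theorem}\label{known}
\begin{enumerate}
\item[(a)] \cite{FS} The algebra $R$ is finitely generated, and each $\Ext^\bullet(X,Y)$ is a finitely generated $R$-module.
\item[(b)] \cite{BCR,FP2,BIKP} One has $W(X\otimes Y)=W(X)\cap W(Y)$. The object $X$ lies in the thick ideal generated by $Y$ if and only if $W(X)\subseteq W(Y)$.
\item[(c)] \cite{Ca,FP1,FP2} The point $[u]$ depends only on the line spanned by $u$ in $J/J^2$. It lies in $W(X)$ if and only if $X$ is not free over $\kk[u]$. Every closed point of $\Proj R$ has the form $[u]$ for some elementary $\mc E\subseteq G$.
\end{enumerate}
\end{theorem}

By (a), \eqref{h-c} and duality, $c(\Sigma^j\kk)$ is bounded by a polynomial in $|j|$.

For a homogeneous $g\in R$ of degree $|g|$, let $X\kos g$ be the cone of $g\colon\Sigma^{-|g|}X\to X$. It is isomorphic to $(\kk\kos g)\otimes X$. Iteration defines $X\kos\mathbf z$ for a finite sequence $\mathbf z$. These Koszul objects have the following standard properties (see \cite{BIK}):
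\begin{enumerate}
\item[(K1)] $g^2$ acts as zero on $X\kos g$, and $W(X\kos g)=W(X)\cap\{g=0\}$;
\item[(K2)] $X\kos fg$ is an extension of $X\kos f$ and $\Sigma^{-|f|}X\kos g$;
\item[(K3)] if $g$ acts as zero on $X$, then $X$ is a summand of $X\kos g$.
\end{enumerate}

By Lemma \ref{ideals} and Theorem \ref{known}(b),
\begin{equation}\label{monotone}
W(Z)\subseteq W(Z')\quad\Longrightarrow\quad\gamma(Z;M)\le\gamma(Z';M).
\end{equation}
Every closed point is the support of a Koszul object, so the next definition makes sense.

\begin{definition}
For a closed point $x\in\Proj R$, the {\em local growth rate} of $M$ at $x$ is $\gamma_x(M)=\gamma(Z;M)$, where $Z$ is any module with $W(Z)=\{x\}$.
\end{definition}

\subsection{Higher Verlinde Categories}\label{Ver}
Let $V$ be the natural representation of $\SL_2$, and let $T(i)$ be the indecomposable tilting module of highest weight $i$. Put $\St_j=S^{p^j-1}V=T(p^j-1)$. The sums of the modules $T(i)$ with $i\ge p^j-1$ form the tensor ideal $\mc I_j$ of tilting modules generated by $\St_j$.

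Let $q=p^r>1$, and let $\mc T$ be the category of tilting modules modulo the morphisms that factor through $\mc I_r$. By \cite{BEO,Co}, $\mc T$ is a full symmetric monoidal subcategory of a finite symmetric tensor category $\Ver_q$ with these properties:
\begin{itemize}
\item the indecomposable projective objects are the $T(i)$ with $q/p-1\le i\le q-2$;
\item all Frobenius--Perron dimensions lie in $\ZZ[2\cos(\pi/q)]$, and $\FPdim V=2\cos(\pi/q)$.
\end{itemize}
As in any finite tensor category, tensoring with a nonzero object is exact and faithful. The function $\FPdim$ is additive, multiplicative and invariant under duality, and it is at least $1$ on nonzero objects \cite{EGNO}.

\section{A local-to-global principle for the growth rate}

\subsection{The Prime Ideal Attached to a Module}
The aim of this section is to show that the growth of $M^{\otimes n}$ is already visible at a single closed point.

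\begin{theorem}\label{local-global}
For every finite group scheme $G$ and every $G$-module $M$,
\[
\gamma(M)=\max_x\gamma_x(M),
\]
where $x$ runs over the closed points of $\Proj R$.
\end{theorem}

We know that $\gamma_x(M)\le\gamma(M)$. So we may assume that $\gamma:=\gamma(M)>0$, and we must find $x$ with $\gamma_x(M)=\gamma$. Choose a polynomial subalgebra $A\subseteq R$, with all generators of the same degree $e>0$, over which $R$ is finite. Let $A_+$ be its ideal of elements of positive degree. Consider the thick ideal
\[
\bI=\{Z\in\bK\mid\gamma(Z;M)<\gamma\}.
\]

\begin{lemma}\label{prime}
There is a finite sequence $\mathbf z$ of homogeneous elements of $A_+$, generating a prime ideal $\fp\ne A_+$, such that $Z:=\kk\kos\mathbf z$ does not lie in $\bI$, while $Z\kos g\in\bI$ for every homogeneous $g\in A_+\setminus\fp$.
\end{lemma}
\begin{proof}
The empty sequence gives $\kk\notin\bI$. Among the sequences with $\kk\kos\mathbf z\notin\bI$, choose one for which the ideal $\fp=(\mathbf z)$ is maximal. The assertion about $Z\kos g$ follows from maximality. If $\fp=A_+$, then $W(Z)=\varnothing$ and $Z\cong0\in\bI$, which is false.

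Suppose that $f,g\in A_+\setminus\fp$ are homogeneous and $fg\in\fp$. By (K2), $Z\kos(fg)^j\in\bI$ for all $j\geq 1$. A power of $\fp$ acts as zero on $Z$ by (K1). By (K3), $Z$ is then a summand of $Z\kos(fg)^j$ for large $j$. This contradicts $Z\notin\bI$, so $\fp$ is prime.
\end{proof}

We fix $\fp$ and $Z$ for the rest of the section. Note that $\gamma(Z;M)=\gamma$.

\subsection{Growth at the Generic Point}
Localization at $\fp$ will mean inverting the homogeneous elements of $A\setminus\fp$. Define
\[
F(X)=\Big(\bigoplus_{i\in\ZZ}\sHom(S,\Sigma^iX)\Big)_\fp .
\]
Since $\fp\neq A_+$, this equals $\Ext^\bullet(S,X)_\fp$, so it is finitely generated over $A_\fp$. Let $b(X)$ be its length as a graded $A_\fp$-module. The length is finite if a power of $\fp$ acts as zero on $X$.

\begin{lemma}\label{cells}
There is a constant $C_1$ with the following property. If $b(X)<\infty$, then for some homogeneous $g\in A_+\setminus\fp$ the morphism $g\colon\Sigma^{-|g|}X\to X$ factors through an object $X'$ which is an iterated extension of at most $C_1b(X)$ shifts of $S$.
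\end{lemma}
\begin{proof}
Let $\ell$ be the Loewy length of $\kk G$. The graded ring $B=F(S)$ is finite over $A_\fp$. Hence it is Noetherian and has finitely many simple graded modules up to shift. Choose for each of them a resolution by finitely generated graded free modules. Let $\beta$ bound the ranks of the first $\ell$ terms of these resolutions. By the horseshoe lemma, the right $B$-module $F(X)$ has a free resolution $Q_\bullet$ with $\rank Q_i\le\beta b(X)$ for $i<\ell$.

We construct objects $X=X_0,X_1,\dots,X_\ell$ such that $F(X_i)$ is a shift of the $i$th syzygy in this resolution. Given $X_i$, multiply the basis elements of $Q_i$ by units of $A_\fp$ so that their images in $F(X_i)$ come from morphisms $\Sigma^jS\to X_i$. Let $Y_i\to X_i$ be the sum of these morphisms, and complete it to a triangle $Y_i\to X_i\to X_{i+1}$. The map $F(Y_i)\to F(X_i)$ is onto. So $F(X_i)\to F(X_{i+1})$ is zero, and $F(X_{i+1})$ is a shift of the next syzygy.

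We now use the ghost lemma (cf.\ \cite{Ro}). If a module $N$ has Loewy length at most $j$, then a composite of $j$ morphisms killed by $F$ induces zero on $\big(\bigoplus_i\sHom(N,\Sigma^i-)\big)_\fp$. This follows by induction on $j$ from the long exact sequence of $\operatorname{rad}N\to N\to N/\operatorname{rad}N$. Taking $N=X$ shows that the composite $\varphi\colon X\to X_\ell$ satisfies $g\varphi=0$ for some homogeneous $g\in A_+\setminus\fp$.

Thus $g\colon\Sigma^{-|g|}X\to X$ factors through the fibre $X'$ of $\varphi$. By the octahedral axiom, $X'$ is an iterated extension of $Y_0,\dots,Y_{\ell-1}$. We may take $C_1=\ell\beta$.
\end{proof}

We have no control over $g$ or over the shifts that occur in $X'$. The next proof avoids this difficulty by applying the lemma once and then taking tensor powers. Rigidity is what allows us to return from $Z^{\otimes m}$ to $Z$.

\begin{proposition}\label{generic}
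There is a constant $C_2$ such that $\gamma^n\le C_2\,b(Z\otimes M^{\otimes n})$ for all $n\ge1$.
\end{proposition}
\begin{proof}
Fix $n$, and put $X=Z\otimes M^{\otimes n}$. Let $g$ and $X'$ be given by Lemma \ref{cells}. Below, $\pi_1,\pi_2$ denote polynomials which may depend on $n$, $g$ and $X'$.

The object $X'^{\otimes m}$ is an iterated extension of at most $(C_1b(X))^m$ objects $\Sigma^jS^{\otimes m}$, where $|j|$ is bounded by a constant times $m$. Since $c(\Sigma^j\kk)$ grows polynomially,
\begin{equation}\label{Xprime}
c(X'^{\otimes m})\le\pi_1(m)\,(C_1b(X)\dim S)^m.
\end{equation}

Put $Y_m=Z\otimes M^{\otimes nm}$. As $Z$ is a summand of $Z\otimes Z^*\otimes Z$, induction shows that it is a summand of $Z^{\otimes m}\otimes(Z^*)^{\otimes(m-1)}$. Hence $Y_m$ is a summand of $X^{\otimes m}\otimes(Z^*)^{\otimes(m-1)}$. The action of $g^m$ on $X^{\otimes m}$ is the $m$th tensor power of the action of $g$ on $X$. It follows that $g^m\colon\Sigma^{-m|g|}Y_m\to Y_m$ factors through $X'^{\otimes m}\otimes(Z^*)^{\otimes(m-1)}$. Applying $\sHom(S,-)$ to the triangle defining $Y_m\kos g^m$ gives
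\[
h(Y_m)\le h\big(X'^{\otimes m}\otimes(Z^*)^{\otimes(m-1)}\big)+h(Y_m\kos g^m).
\]
By (K2), $Y_m\kos g^m$ is an iterated extension of $m$ shifts of $(Z\kos g)\otimes M^{\otimes nm}$, each by at most $m|g|$. Put $C_2=C_1c(Z)\dim S$, which does not depend on $n$. From \eqref{c-props}, \eqref{h-c} and \eqref{Xprime} we obtain
\[
c(Y_m)\le\pi_2(m)\Big((C_2b(X))^m+c\big((Z\kos g)\otimes M^{\otimes nm}\big)\Big).
\]

For $0\le i<n$ we have $c(Z\otimes M^{\otimes(nm+i)})\le c(Y_m)c(M)^i$. Therefore $\limsup_m c(Y_m)^{1/m}=\gamma(Z;M)^n=\gamma^n$. Taking $m$th roots in the last display gives
\[
\gamma^n\le\max\{C_2b(X),\ \gamma(Z\kos g;M)^n\}.
\]
The second term is less than $\gamma^n$ by Lemma \ref{prime}, and the result follows.
\end{proof}

\subsection{Specialization to a Closed Point}
It remains to move from $\fp$ to a closed point.

\begin{proof}[Proof of Theorem \ref{local-global}]
Let $t\ge1$ be the Krull dimension of $A/\fp$. Choose $y_1,\dots,y_t\in A$ of degree $e$ such that $A/\fp$ is finite over $\kk[y_1,\dots,y_t]$. For a module $N$ and $0\le j<t$, put
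\[
L_j=\Ext^{\ge1}\big(S,\ (Z\otimes N)\kos(y_1,\dots,y_j)\big).
\]
This $A$-module is killed by a power of $\fp+(y_1,\dots,y_j)$. So it is finitely generated over $\kk[y_{j+1},\dots,y_t]$. Let $r_j$ be its rank over that ring.

Filter $L_0$ by shifts of modules $A/\mathfrak q$, with $\mathfrak q\supseteq\fp$ a homogeneous prime. Exactly $b(Z\otimes N)$ of the factors have $\mathfrak q=\fp$, and each of these has positive rank. Hence $b(Z\otimes N)\le r_0$.

Let $1\le j<t$. By Nakayama's lemma at the prime $(y_j)$, the rank of $L_{j-1}/y_jL_{j-1}$ over $\kk[y_{j+1},\dots,y_t]$ is at least $r_{j-1}$. The long exact sequence shows that $L_{j-1}/y_jL_{j-1}\to L_j$ is injective in degrees greater than $e$. Thus $r_{j-1}\le r_j$.

Put $Z'=Z\kos(y_1,\dots,y_{t-1})$. The set $W(Z')$ consists of finitely many closed points. Also $Z'\kos y_t$ has empty support, so $y_t$ acts invertibly on $Z'$. Therefore $L_{t-1}$ is free over $\kk[y_t]$, generated in degrees $1,\dots,e$, and
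\[
b(Z\otimes N)\le r_{t-1}=\sum_{i=1}^e h(\Sigma^iZ'\otimes N)\le C_3\,c(Z'\otimes N),
\]
with $C_3$ independent of $N$. Taking $N=M^{\otimes n}$ and using Proposition \ref{generic}, we get $\gamma(Z';M)\ge\gamma$.

Finally, $Z'$ has the same support as a finite direct sum of modules, each supported at a single point $x\in W(Z')$. By \eqref{monotone}, $\gamma_x(M)\ge\gamma$ for one of these points.
\end{proof}

\section{The numerical tensor product property}

\subsection{Finite Subgroups of the Additive Group}
We first treat a subgroup scheme $\Gamma\subset\Ga$ of order $q=p^r>1$. Its coordinate ring is $\kk[z]/(f)$, where $f$ is an additive polynomial of degree $q$. Identify $\Ga$ with a maximal unipotent subgroup $U\subset\SL_2$. Then $S^jV$ is the space $\kk[z]_{\le j}$ of polynomials of degree at most $j$, on which $U$ acts by translation. We write $\St=\St_{r-1}=\kk[z]_{<q/p}$. Let $P_\Gamma$ be the sum of the modules $T(i)$ with $q/p-1\le i\le q-2$, restricted to $\Gamma$.

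\begin{proposition}\label{functor}
There is a $\kk$-linear symmetric monoidal functor
\[
\Phi_\Gamma\colon\stmod(\kk\Gamma)\to\Ver_q,
\]
with $\Phi_\Gamma(T|_\Gamma)\cong T$ for tilting modules $T$, and there is a constant $C>0$ such that
\[
C^{-1}\FPdim\Phi_\Gamma(X)\le\dim\sHom_\Gamma(P_\Gamma,X)\le C\FPdim\Phi_\Gamma(X)
\]
for all $\Gamma$-modules $X$.
\end{proposition}

\begin{proof}
The module $\St_r=\kk[z]_{<q}$ restricts to the regular representation of $\Gamma$. So restriction induces a symmetric monoidal functor $\mc T\to\stmod(\kk\Gamma)$, which we omit from the notation. Let $\mc P\subseteq\mc T$ be the category of projective objects of $\Ver_q$.

\smallskip\noindent{\em Step 1: A homological functor.}
Objects of $\Ver_q$ correspond to linear contravariant functors from $\mc P$ to finite dimensional vector spaces. We may therefore define $\Psi\colon\stmod(\kk\Gamma)\to\Ver_q$ by
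\[
\Hom(P,\Psi X)=\sHom_\Gamma(P,X),\qquad P\in\mc P.
\]
It takes distinguished triangles to exact sequences. Restriction of morphisms gives natural maps $\iota_T\colon T\to\Psi T$ for $T\in\mc T$.

The tensor product of $\Ver_q$ is exact. So a morphism $N_1\otimes N_2\to N_3$ amounts to a family of bilinear maps $\Hom(P,N_1)\times\Hom(P',N_2)\to\Hom(P\otimes P',N_3)$, natural in $P,P'\in\mc P$. The tensor product of stable morphisms thus defines a product $\Psi X\otimes\Psi Y\to\Psi(X\otimes Y)$. It is associative and commutative, has unit $\iota_{\mathbf 1}$, and is compatible with $\iota$. In particular, $\Lambda=\Psi\kk$ is a commutative algebra, each $\Psi X$ is a $\Lambda$-module, and there are natural maps
\[
\kappa_{X,Y}\colon\Psi X\otimes_\Lambda\Psi Y\to\Psi(X\otimes Y).
\]

For $T\in\mc T$, let $\theta_T\colon T\otimes\Psi X\to\Psi(T\otimes X)$ be the map given by $\iota_T$ and the product. By the rigidity axioms it is invertible, with inverse
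\[
\Psi(T\otimes X)\to T\otimes T^*\otimes\Psi(T\otimes X)\xrightarrow{\,T\otimes\theta_{T^*}\,}T\otimes\Psi(T^*\otimes T\otimes X)\to T\otimes\Psi X.
\]
The map $\theta_T$ identifies $\kappa_{T\otimes X,Y}$ with $T\otimes\kappa_{X,Y}$. As $\kappa_{\kk,Y}$ is invertible, so is $\kappa_{T,Y}$ for all $T\in\mc T$.

\smallskip\noindent{\em Step 2: The algebra $\Lambda$ is local.}
Let $\epsilon\colon V\to\kk$ be the coefficient of $z$. It is a $U$-homomorphism with kernel $\kk$. Put $v=\Psi(\epsilon)\iota_V\colon V\to\Lambda$, and let $\fm\subseteq\Lambda$ be the ideal generated by its image. The $j$-fold product $V^{\otimes j}\to\Lambda$ is $\Psi(\epsilon^{\otimes j})\iota_{V^{\otimes j}}$. Since $\epsilon^{\otimes(q-1)}$ factors through the projective $\Gamma$-module $S^{q-1}V$, we have $\fm^{q-1}=0$. The $\Gamma$-module $\St$ has dimension $q/p$, so it is not projective. Hence $\sHom_\Gamma(\St,\kk)\ne0$ and $\Lambda\neq0$.

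Let $P=T(i)$ with $i\le q-2$. The matrix coefficients of $U$ on $P$ are polynomials in $z$ of degree less than $q$. Therefore
\[
\Hom_\Gamma(P,\kk)=\Hom_U(P,\kk)=\bigoplus_{j\ge0}\Hom_{\SL_2}(P,S^jV).
\]
The second equality is Frobenius reciprocity for $\kk[\SL_2/U]=\bigoplus_jS^jV$, whose counit on $S^jV$ is induced by $\epsilon^{\otimes j}$. The kernel of $V^{\otimes j}\to S^jV$ has a good filtration, so every $\SL_2$-map from the tilting module $P$ to $S^jV$ lifts to $V^{\otimes j}$ (see \cite[II.4 and II.E]{J}). Thus every $\Gamma$-map $P\to\kk$ is a sum of composites $\epsilon^{\otimes j}\psi$, with $\psi\colon P\to V^{\otimes j}$ an $\SL_2$-map.

It follows that $\Lambda$ is the sum of $\fm$ and the image of $\mathbf 1$. Since $\mathbf 1$ is simple and $\fm$ is nilpotent, $\Lambda/\fm\cong\mathbf 1$.

\smallskip\noindent{\em Step 3: Each $\Psi X$ is flat over $\Lambda$.}
The sequence $0\to\kk\to V\to\kk\to0$ gives an exact sequence
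\[
\Psi\kk\to\Psi V\to\Psi\kk .
\]
Here $\Psi V\cong V\otimes\Lambda$ and the second map has image $\fm$. So $\fm$ is the cokernel of the first map. Apply $-\otimes_\Lambda\Psi X$ to this sequence. By Step 1 the result is $\Psi X\to\Psi(V\otimes X)\to\Psi X$, which is again exact. Hence $\fm\otimes_\Lambda\Psi X\to\Psi X$ is injective.

Let $\Tor_i(-,\Psi X)$ be the left derived functors of $-\otimes_\Lambda\Psi X$, and let $N\in\Ver_q$. Tensoring a projective resolution of $N$ with $\Lambda$ shows that $\Tor_1(N\otimes\Lambda,\Psi X)=0$. Regard $N$ as a $\Lambda$-module killed by $\fm$. The sequence $0\to N\otimes\fm\to N\otimes\Lambda\to N\to0$ then gives $\Tor_1(N,\Psi X)=0$. Every $\Lambda$-module has a finite filtration with factors of this form, so $-\otimes_\Lambda\Psi X$ is exact.

\smallskip\noindent{\em Step 4: Each $\kappa_{X,Y}$ is invertible.}
Fix $Y$. By Step 3, the source and target of $\kappa_{X,Y}$ are homological functors of $X$. The trivial module is the only simple $\Gamma$-module. By the five lemma it is enough to treat $X=\Sigma^i\kk$ for all $i\in\ZZ$.

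The divided derivative $z^m\mapsto\binom{m}{q/p}z^{m-q/p}$ commutes with translations. By Lucas' theorem it gives an exact sequence
\[
0\to\St\to\kk[z]_{<q}\to S^{q-q/p-1}V\to0.
\]
The last term has highest weight $(p-1)p^{r-1}-1$, so it is a simple $\SL_2$-module and hence tilting. Thus $\Sigma\St$ is stably isomorphic to the restriction of a tilting module. By duality the same holds for $\Sigma^{-1}\St$, and therefore for
\[
\St^{\otimes|i|}\otimes\Sigma^i\kk\cong(\Sigma^{\pm1}\St)^{\otimes|i|}.
\]
By Step 1, $\St^{\otimes|i|}\otimes\kappa_{\Sigma^i\kk,Y}$ is invertible. Since $\St$ is nonzero in $\Ver_q$, the map $\kappa_{\Sigma^i\kk,Y}$ is invertible.

\smallskip\noindent{\em Step 5: Conclusion.}
Put $\Phi_\Gamma(X)=(\Lambda/\fm)\otimes_\Lambda\Psi X$. By Steps 2 and 4 this functor is symmetric monoidal, and $\theta_T$ gives $\Phi_\Gamma(T)\cong T$. By Step 3, $\Psi X$ has a filtration with factors $(\fm^j/\fm^{j+1})\otimes\Phi_\Gamma(X)$. Hence
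\[
\FPdim\Psi X=\FPdim\Lambda\cdot\FPdim\Phi_\Gamma(X).
\]
The number $\dim\sHom_\Gamma(P_\Gamma,X)$ is the length of $\Psi X$. As $\Ver_q$ has finitely many simple objects, length and Frobenius--Perron dimension agree up to a bounded factor.
\end{proof}

\subsection{Computation of the Local Growth Rates}
We next attach a closed point to $\Gamma$ and show that all closed points are obtained in this way.

The group scheme $\Gamma$ is elementary. The polynomials of degree less than $q$ form a subcoalgebra of $\kk[z]$ which maps isomorphically onto the coordinate ring of $\Gamma$. Dualizing gives
\[
\kk\Gamma=\kk[u_0,\dots,u_{r-1}]/(u_i^p),
\]
where $u_i$ is the coefficient of $z^{p^i}$. Put $u_\Gamma=u_{r-1}$. This element acts as zero on $\St$, and $\St$ is free of rank one over $\kk\Gamma/(u_\Gamma)$. By Theorem \ref{known}(c), the support of $\St$ over $\Gamma$ is the single point $[u_\Gamma]$. The module $P_\Gamma$ has $\St$ as a summand and lies in the ideal generated by $\St$, so it has the same support.

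By an {\em additive subgroup} of $G$ we mean a nontrivial subgroup scheme $\Gamma\subseteq G$ together with a closed embedding $\Gamma\hookrightarrow\Ga$. It determines the closed point $x_\Gamma=[u_\Gamma]\in\Proj R$.

\begin{lemma}\label{points}
Every closed point of $\Proj R$ equals $x_\Gamma$ for some additive subgroup $\Gamma$ of $G$.
\end{lemma}
\begin{proof}
Write the point as $[u]$, with $u\in J\setminus J^2$ for an elementary $\mc E\subseteq G$. Let $Q=(J/J^2)^*$ be the space of primitive elements in the coordinate ring of $\mc E$. It is closed under $p$th powers, and the coordinate ring is the restricted enveloping algebra of the abelian restricted Lie algebra $Q$. The element $u$ is a nonzero functional on $Q$. Define
\[
Q_j=\{\phi\in Q\mid u(\phi^{p^i})=0\text{ for }0\le i<j\}.
\]
Since $\kk$ is perfect, $Q_{j+1}$ is a subspace of $Q_j$ of codimension at most one. Let $r\ge1$ be minimal with $Q_r=Q_{r+1}$. Then $Q_r$ has codimension $r$ in $Q$ and is closed under $p$th powers.

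Choose $z\in Q_{r-1}\setminus Q_r$. For $0\le i<r$ the element $z^{p^i}$ lies in $Q_{r-1-i}\setminus Q_{r-i}$, so these elements give a basis of $Q/Q_r$. The Hopf ideal generated by $Q_r$ therefore defines a subgroup scheme $\Gamma\subseteq\mc E$ of order $p^r$, which $z$ embeds in $\Ga$. Both $u$ and $u_\Gamma$ vanish on $Q_r$ and on $z^{p^i}$ for $i<r-1$, and neither vanishes on $z^{p^{r-1}}$. They span the same line in $J/J^2$, so $[u]=x_\Gamma$.
\end{proof}

\begin{theorem}\label{local-rate}
Let $\Gamma$ be an additive subgroup of $G$, and let $x=x_\Gamma$. Then
\[
\gamma_x(M)=\FPdim\Phi_\Gamma(M|_\Gamma)
\]
for all $G$-modules $M$. Consequently, for every closed point $x\in\Proj R$:
\begin{enumerate}
\item[(a)] $\gamma_x(M\oplus N)=\gamma_x(M)+\gamma_x(N)$;
\item[(b)] $\gamma_x(M\otimes N)=\gamma_x(M)\gamma_x(N)$;
\item[(c)] $\gamma_x(M^*)=\gamma_x(M)$;
\item[(d)] the zeros of $\gamma_x$ form the completely prime ideal $\{M\mid x\notin W(M)\}$.
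\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Coind$ be the right adjoint of restriction from $G$ to $\Gamma$, and put $Z_x=\Coind P_\Gamma$. We have $\Ext^\bullet_G(S,Z_x)=\Ext^\bullet_\Gamma(S,P_\Gamma)$, with $R$ acting through the restriction map, which is finite. As $\kk$ is a summand of $S$, the support of this module over the cohomology of $\Gamma$ is $\{[u_\Gamma]\}$. Hence $W(Z_x)=\{x\}$.

The functor $\Coind$ is exact, preserves projectives, and multiplies dimensions by the index $[G:\Gamma]$. Also $Z_x\otimes N\cong\Coind(P_\Gamma\otimes N)$, and $P_\Gamma$ is self-dual. Adjunction, together with \eqref{h-c} for $G$ and for $\Gamma$, gives
\[
\dim\sHom_\Gamma(P_\Gamma,N)\le c(Z_x\otimes N)\le[G:\Gamma]\,|\Gamma|\,\dim\sHom_\Gamma(P_\Gamma,N).
\]
By Proposition \ref{functor}, $c(Z_x\otimes N)$ and $\FPdim\Phi_\Gamma(N)$ agree up to a factor bounded independently of $N$. Taking $N=M^{\otimes n}$ proves the formula for $\gamma_x(M)$.

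Parts (a)--(c) follow from Lemma \ref{points}, because $\Phi_\Gamma$ is additive and monoidal and so preserves duals. For (d), the comparison above shows that $\gamma_x(M)=0$ if and only if $Z_x\otimes M\cong0$, that is, if and only if $x\notin W(M)$.
\end{proof}

\section{The Benson--Symonds invariant for finite group schemes}

\subsection{The Formula and Its Consequences}
Theorem \ref{local-global}, Lemma \ref{points} and Theorem \ref{local-rate} together give our main result.

\begin{theorem}\label{main}
Let $G$ be a finite group scheme whose group algebra is not semisimple. For every $G$-module $M$,
\[
\gamma(M)=\max_\Gamma\ \FPdim\Phi_\Gamma(M|_\Gamma),
\]
where $\Gamma$ runs over the additive subgroups of $G$.
\end{theorem}

If $\kk G$ is semisimple, then $\gamma$ vanishes identically. So the next corollary settles the Problem for all finite group schemes.

\begin{corollary}\label{answers}
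Let $q$ be the largest order of an additive subgroup of $G$. For a finite group of $p$-rank $r$ this is $q=p^r$.
\begin{enumerate}
\item[(a)] The numbers $\gamma(M)$ and $\gamma_x(M)$ lie in $\ZZ[2\cos(\pi/q)]$. As $M$ and $x$ vary, they take only finitely many values below any given bound.
\item[(b)] $\gamma(M\otimes M^*)=\gamma(M)^2$ and $\gamma(M\oplus M^*)=2\gamma(M)$ for all $M$.
\item[(c)] If $1<\gamma(M)<2$, then $\gamma(M)=2\cos(\pi/m)$ for a divisor $m$ of $q$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) Each of these numbers is a nonnegative integer combination of the dimensions of the simple objects of $\Ver_{q'}$, for some $q'\mid q$. These finitely many dimensions are at least $1$ and lie in $\ZZ[2\cos(\pi/q')]\subseteq\ZZ[2\cos(\pi/q)]$.

(b) By Theorem \ref{local-rate}, $\gamma_x(M\otimes M^*)=\gamma_x(M)^2$ and $\gamma_x(M\oplus M^*)=2\gamma_x(M)$ for each $x$. Now apply Theorem \ref{local-global}.

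(c) The number $\gamma(M)$ is totally real by (a). As a Frobenius--Perron dimension, it is at least the absolute value of each of its conjugates. By Kronecker's theorem it equals $2\cos(\pi/m)$ for some $m\ge4$. The field generated by this number has conductor $m$ for odd $m$ and $2m$ for even $m$. This conductor divides $q$ if $p$ is odd, and it divides $2q$ if $p=2$. In both cases $m\mid q$.
\end{proof}

\begin{example}
The ring in (a) is best possible. Take $G=\Gamma\subset\Ga$ of order $q$ and $M=V$. The powers $V^{\otimes n}$ are tilting modules. By Proposition \ref{functor}, $T(i)|_\Gamma$ is projective exactly when $i\ge q-1$. So $c(V^{\otimes n})$ agrees with $(\FPdim V)^n$ up to a bounded factor, and $\gamma(V)=2\cos(\pi/q)$. For elementary abelian groups this is the value found in \cite{BS}.
\end{example}

\section{Growth rates without complete primeness}\label{BW}

\subsection{The Benson--Witherspoon Hopf Algebras}
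In this section we examine what remains true when the tensor product is not commutative. Let $G$ be a finite group of order divisible by $p$, and let a finite group $L$ act on $G$ by automorphisms. Let $H_{G,L}$ be the smash coproduct Hopf algebra of \cite{BW}. Its modules are the $L$-graded $\kk G$-modules $M=\bigoplus_{l\in L}M_l$, with
\[
(M\otimes N)_l=\bigoplus_{ab=l}M_a\otimes{}^aN_b,\qquad (M^*)_l={}^l(M_{l^{-1}})^*.
\]
Here ${}^aN$ is the twist of $N$ by $a$. One has $c(M)=\sum_lc(M_l)$. We write $N[l]$ for the $\kk G$-module $N$ placed in degree $l$.

For a closed point $x\in\Proj R$, define an $L\times L$ matrix by
\[
D_x(M)_{a,b}=\gamma_x({}^aM_{a^{-1}b}).
\]
Theorem \ref{local-rate} and the formulas above give
\begin{equation}\label{D-props}
D_x(M\otimes N)=D_x(M)D_x(N),\qquad D_x(M^*)=D_x(M)^{T}.
\end{equation}
Let $\rho$ denote the spectral radius of a matrix, and let $\|\cdot\|$ be the Euclidean operator norm.

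\begin{theorem}\label{matrix}
For every $H_{G,L}$-module $M$,
\[
\gamma(M)=\max_x\rho(D_x(M)),\qquad\gamma(M\otimes M^*)=\max_x\|D_x(M)\|^2.
\]
In particular, $\gamma(M)$ is an algebraic integer.
\end{theorem}
\begin{proof}
Write $|D|$ for the sum of the entries of a matrix $D$. For an $H_{G,L}$-module $N$, consider the $\kk G$-module $\widehat N=\bigoplus_{a,b}{}^aN_{a^{-1}b}$. Then $c(\widehat N)=|L|\,c(N)$ and $\gamma_x(\widehat N)=|D_x(N)|$. Taking $N=M^{\otimes n}$ gives $|D_x(M)^n|\le|L|\,c(M^{\otimes n})$. Hence $\rho(D_x(M))\le\gamma(M)$.

For the other inequality, note that $\widehat{N^{\otimes m}}$ is a summand of $\widehat N^{\otimes m}$, so $\gamma(N)\le\gamma(\widehat N)$. By Theorem \ref{local-global},
\[
\gamma(M)^n=\gamma(M^{\otimes n})\le\max_x|D_x(M)^n|.
\]
The entries of $D_x(M)$ are at most $\dim M$. By Corollary \ref{answers}(a), only finitely many matrices $D_x(M)$ occur. Taking $n$th roots and letting $n\to\infty$ proves the first formula, and the second follows from \eqref{D-props}. Finally, $\rho(D_x(M))$ is an eigenvalue of a matrix of algebraic integers, by the Perron--Frobenius theorem.
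\end{proof}

\subsection{A Criterion for Complete Primeness}
We can now show that for these Hopf algebras the identity of Benson and Symonds characterizes complete primeness.

\begin{theorem}\label{equiv}
The following are equivalent:
\begin{enumerate}
\item[(a)] $\gamma(M\otimes M^*)=\gamma(M)^2$ for all $H_{G,L}$-modules $M$;
\item[(b)] every prime ideal of $\stmod(H_{G,L})$ is completely prime;
\item[(c)] $L$ fixes every closed point of $\Proj R$.
\end{enumerate}
\end{theorem}
\begin{proof}
(c $\Rightarrow$ a) Twisting preserves supports, so $\gamma_x({}^aN)=\gamma_x(N)$ by the definition of $\gamma_x$. Every row sum and every column sum of $D_x(M)$ is then $\sum_l\gamma_x(M_l)$. For a nonnegative matrix with this property, the common sum is both the spectral radius and the norm. Apply Theorem \ref{matrix}.

(c $\Rightarrow$ b) Let $\bI$ be a thick right ideal. It is closed under summands and under right tensoring with the objects $N[l]$. So there is a thick ideal $\bI_0$ of $\stmod(\kk G)$ such that $M\in\bI$ if and only if $M_l\in\bI_0$ for all $l$. Since $W({}^aN)=W(N)$, Theorem \ref{known}(b) shows that $\bI_0$ is closed under twisting. Hence $\bI$ is two-sided, and (b) follows from \cite[Theorem 3.2.1]{NVY}.

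(a or b $\Rightarrow$ c) Suppose that $l\in L$ moves a closed point $x$. Choose $Z$ with $W(Z)=\{x\}$, and put $M=Z[l]$. Then $M\not\cong0$, while $M\otimes M=(Z\otimes{}^lZ)[l^2]\cong0$. By \cite[Theorem 4.2.1]{NVY}, (b) fails. Also $\gamma(M)=0$. On the other hand, $M$ is a summand of $(M\otimes M^*)^{\otimes n}\otimes M$ for every $n$, so $\gamma(M\otimes M^*)\ge1$. Thus (a) fails.
\end{proof}

\begin{example}
Without complete primeness, $\gamma(M)$ need not be cyclotomic. Let $L=\ZZ/m$ permute the factors $C_i$ of $G=(\ZZ/p)^m$ cyclically. Let $Z_i$ be the permutation module on $G/C_i$, so that ${}^aZ_i=Z_{i+a}$. Its support is the single point $x_i$ belonging to $C_i$. Since $C_i$ acts trivially on $Z_i$, Theorem \ref{local-rate} gives $\gamma_{x_i}(Z_i)=p^{m-1}$.

Given any $m\times m$ matrix $B=(n_{a,b})$ of nonnegative integers, put
\[
M_l=\bigoplus_{a}Z_{-a}^{\oplus n_{a,a+l}}.
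\]
Then $D_{x_j}(M)=p^{m-1}(n_{a-j,b-j})$, and $D_x(M)=0$ at all other points. Therefore $\gamma(M)=p^{m-1}\rho(B)$. If $B$ is the companion matrix of $t^3-t-1$, then $\gamma(M)$ generates a non-normal cubic field.
\end{example}

\begin{thebibliography}{BIKP}

\bibitem[Be]{Be} D. J. Benson, {\em Modular representation theory and commutative Banach rings}, Mem. Amer. Math. Soc. {\bf 298} (2024).

\bibitem[BCR]{BCR} D. J. Benson, J. F. Carlson, and J. Rickard, {\em Thick subcategories of the stable module category}, Fund. Math. {\bf 153} (1997), 59--80.

\bibitem[BEO]{BEO} D. Benson, P. Etingof, and V. Ostrik, {\em New incompressible symmetric tensor categories in positive characteristic}, Duke Math. J. {\bf 172} (2023), 105--200.

\bibitem[BIK]{BIK} D. Benson, S. B. Iyengar, and H. Krause, {\em Local cohomology and support for triangulated categories}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008).

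\bibitem[BIKP]{BIKP} D. Benson, S. B. Iyengar, H. Krause, and J. Pevtsova, {\em Stratification for module categories of finite group schemes}, J. Amer. Math. Soc. {\bf 31} (2018), 265--302.

\bibitem[BS]{BS} D. Benson and P. Symonds, {\em The non-projective part of the tensor powers of a module}, J. Lond. Math. Soc. {\bf 101} (2020), 828--856.

\bibitem[BW]{BW} D. Benson and S. Witherspoon, {\em Examples of support varieties for Hopf algebras with noncommutative tensor products}, Arch. Math. {\bf 102} (2014), 513--520.

\bibitem[Ca]{Ca} J. F. Carlson, {\em The varieties and the cohomology ring of a module}, J. Algebra {\bf 85} (1983), 104--143.

\bibitem[CHU]{CHU} A. Chirvasitu, T. Hudson, and A. Upadhyay, {\em Recursive sequences attached to modular representations of finite groups}, J. Algebra {\bf 602} (2022).

\bibitem[Co]{Co} K. Coulembier, {\em Monoidal abelian envelopes}, Compos. Math. {\bf 157} (2021), 1584--1609.

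\bibitem[CEO]{CEO} K. Coulembier, P. Etingof, and V. Ostrik, {\em On Frobenius exact symmetric tensor categories}, with an appendix by A. Kleshchev, Ann. of Math. {\bf 197} (2023), 1235--1279.

\bibitem[CF1]{CF1} K. Coulembier and J. Flake, {\em Towards higher Frobenius functors for symmetric tensor categories}, Selecta Math. (2026).

\bibitem[CF2]{CF2} K. Coulembier and J. Flake, {\em The Benson--Etingof--Ostrik conjecture for finite tensor categories}, arXiv:2610.04096.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, and V. Ostrik, {\em Tensor categories}, Math. Surveys Monogr. {\bf 205}, Amer. Math. Soc., 2015.

\bibitem[FP1]{FP1} E. M. Friedlander and J. Pevtsova, {\em Representation-theoretic support spaces for finite group schemes}, Amer. J. Math. {\bf 127} (2005), 379--420; erratum, {\bf 128} (2006).

\bibitem[FP2]{FP2} E. M. Friedlander and J. Pevtsova, {\em $\Pi$-supports for modules for finite group schemes}, Duke Math. J. {\bf 139} (2007), 317--368.

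\bibitem[FS]{FS} E. M. Friedlander and A. Suslin, {\em Cohomology of finite group schemes over a field}, Invent. Math. {\bf 127} (1997), 209--270.

\bibitem[J]{J} J. C. Jantzen, {\em Representations of algebraic groups}, 2nd ed., Math. Surveys Monogr. {\bf 107}, Amer. Math. Soc., 2003.

\bibitem[NVY]{NVY} D. K. Nakano, K. B. Vashaw, and M. T. Yakimov, {\em Noncommutative tensor triangular geometry and the tensor product property for support maps}, arXiv:2008.09924.

\bibitem[O]{O} OpenAI, {\em Fiber functors for finite symmetric tensor categories in positive characteristic}, preprint (2026), github.com/openai/math.

\bibitem[Ro]{Ro} R. Rouquier, {\em Dimensions of triangulated categories}, J. K-Theory {\bf 1} (2008), 193--256.

\bibitem[Sh]{Sh} A. Sherman, {\em Semi-exact functors and the conjecture of Coulembier and Flake}, arXiv:2611.24471.

\end{thebibliography}

\end{document}
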